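# Periodic monopoles and difference modules in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a non-abelian Hodge correspondence for linear difference systems with rational coefficients in any number of variables. Semisimple difference modules over $\mathbb C(s_1,\dots,s_n)$ are equivalent, as a tensor category, to tempered pure imaginary monopoles on $(S^1\times\mathbb C)^n$ with singularities in codimension three. The monopoles are constructed by a Nahm transform of wild harmonic bundles on $(\mathbb C^*)^n$, which we identify with the algebraic Mellin transform.

## 1. Introduction

### 1.1. Periodic monopoles in several variables

Let $X=(\mathbb R/\mathbb Z)^n\times\mathbb C^n$, with coordinates $(t,w)$, and let $X^{\rm cov}$ be its universal cover. We write
$$w=x+iy,\qquad s=t+iy,\qquad \tau=t-x .$$
The flat manifold $\mathbb R^n_r\times X$ has two anticommuting complex structures $I$ and $J$. Their holomorphic coordinates are $(r+it,w)$ and $(x+ir,s)$, respectively.

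A *monopole* on an open subset of $X$ is a Hermitian bundle $(E,h)$ with a unitary connection $\nabla$ and anti-Hermitian endomorphisms $\phi_1,\dots,\phi_n$, such that the curvature of $\widetilde\nabla=\nabla+\sum\phi_j\,dr_j$ is of type $(1,1)$ for both $I$ and $J$. For $n=1$ this is the Bogomolny equation. For $n\ge2$ the system is overdetermined. It implies the Hermitian–Einstein equation $\Lambda F=0$ for $J$. A morphism of monopoles is a bundle map commuting with $\nabla$ and the $\phi_j$.

An *arrangement* $\mathcal H\subset\mathbb C^n_s$ is a union of finitely many $\mathbb Z^n$-orbits of hyperplanes $\ell(s)=c$, where $\ell$ is a primitive integral linear form. Let $Z(\mathcal H)\subset X$ be the union of the corresponding subspaces $\{\ell(x)=0,\ \ell(s)=c\}$, which have codimension three. Our monopoles are defined on $X\setminus Z(\mathcal H)$ for some $\mathcal H$, which we are free to enlarge.

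Recall from [M1] that a monopole on $S^1\times\mathbb C_u$ minus a finite set is of *GCK type* if its singularities are of Dirac type, and $F\to0$ and $\phi=O(\log|u|)$ at infinity. The eigenvalues $g(u)$ of the holonomy of $\nabla_t-i\phi$ are then Puiseux series at $u=\infty$.

For a primitive $v\in\mathbb Z^n$ and $P\in X$, the map $(t',u)\mapsto P+(t'v,uv)$ embeds $S^1\times\mathbb C$ in $X$. We call its image a *line*. A monopole restricts to a monopole on each line, with Higgs field $\sum v_j\phi_j$.

**Definition 1.1.** A monopole is *pure imaginary* if, for every primitive $v$ and almost every $P\in\{x=0\}$, its restriction to the line is of GCK type and satisfies
$$\operatorname{Res}_{u=\infty}\,u\,d\log g\in i\mathbb R\tag{1.1}$$
for every eigenvalue $g$ of the holonomy.

### 1.2. The associated difference module

Put $K=\mathbb C(s_1,\dots,s_n)$. A *difference module* is a finite dimensional $K$-vector space with an action $\sigma$ of $\mathbb Z^n$ such that $\sigma^v(f(s)m)=f(s+v)\sigma^v(m)$.

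For a monopole $E$, the operators $\nabla_{x_j}+i\phi_j$ and $\nabla_{\bar s_j}$ commute. Sections killed by them are called *mini-holomorphic*. By parallel transport in $x$, they define a $\mathbb Z^n$-equivariant holomorphic bundle $\mathcal E$ on $\mathbb C^n\setminus\mathcal H$. The norm of a section of $\mathcal E$ is a function of $(\tau,s)$.

**Definition 1.2.** A meromorphic section $f$ of $\mathcal E$ is *moderate* if, for $\tau$ in any given compact set, there are a polynomial $b\neq0$ and a constant $C$ with
$$|b(s)f|_h\le C(1+|s|)^C .$$
Let $\mathbf M(E)$ be the $K$-vector space of moderate sections. We call $E$ *tempered* if $\mathbf M(E)$ and $\mathbf M(E^\vee)$ span the generic fibres of $\mathcal E$ and $\mathcal E^\vee$.

The pairing of moderate sections of $\mathcal E$ and $\mathcal E^\vee$ is rational, by the theorems of Riemann and Liouville. Hence, if $E$ is tempered, $\mathbf M(E)$ has dimension $\operatorname{rank}E$. The deck transformations make it a difference module. Tempered pure imaginary monopoles are closed under direct sums, direct summands, duals and tensor products, and $\mathbf M$ commutes with these operations.

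### 1.3. Main theorem

**Theorem 1.3.** *For every $n\ge1$, the functor $\mathbf M$ is an equivalence of tensor categories from tempered pure imaginary monopoles on $(S^1\times\mathbb C)^n$ to semisimple difference modules over $\mathbb C(s_1,\dots,s_n)$.*

Thus a difference module comes from such a monopole if and only if it is semisimple. By polar decomposition, the monopole is unique up to isometric isomorphism. No regularity or genericity is assumed, either along the poles or at infinity.

**Corollary 1.4.** *Let $E$ be the monopole of a semisimple difference module $M$.*

1. *The Galois group of $M$ is the complexification of a compact group, namely the closure of the group of $\widetilde\nabla$-parallel transports from $(0,P)$ to the points $(r,P)$.*
2. *For generic $w$, the joint eigenvalues $g=(g_1,\dots,g_n)$ of the holonomies of the $\nabla_{t_j}-i\phi_j$ form the fibre of an algebraic subvariety of $(\mathbb C^*)^n\times\mathbb C^n$. This subvariety is Lagrangian for $\sum dw_j\wedge d\log g_j$.*

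For example, let $U\subset(\mathbb C^*)^n$ be a smooth connected closed subvariety with $\chi(U)\ne0$. The contiguity relations of the Euler integrals $\int z^s\eta$ on $U$ form a simple difference module of rank $|\chi(U)|$ (see [LS]). The theorem attaches to it an irreducible monopole of that rank.

**Remark 1.5.** For $n=1$, temperedness is automatic [M1, §7.2]. For $n\ge2$ it is part of our definition, and we do not derive it from curvature bounds. Condition (1.1) selects canonical parabolic weights, as in Corlette's theorem and its wild version. We do not treat other weights.

### 1.4. Previous works

Mochizuki [M1] classified monopoles of GCK type on $S^1\times\mathbb C$ by polystable parabolic difference modules. The case $n=1$ of Theorem 1.3 is essentially contained in his result. He treated $q$-difference and elliptic difference modules in one variable in [M2, M3]. As noted in [M1], these are one-dimensional instances of the non-abelian Hodge theory proposed by Kontsevich and Soibelman [KS].

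Periodic monopoles in several variables occur as Berry connections in the work of Cecotti, Gaiotto and Vafa [CGV], together with a generalized Nahm transform. Ferrari and Zhang [FZ] relate them to difference equations. Both works use physical arguments. The Nahm transform for $n=1$ is due to Cherkis and Kapustin [CK]. Bonsdorff [B] and Frejlich–Jardim [FJ] constructed hyperholomorphic Nahm transforms of Higgs bundles on compact curves.

We use two deep results: the existence and local structure of wild pluri-harmonic metrics [M4], which extends Corlette's theorem [C], and the one-variable asymptotics of [M1].

### 1.5. Outline

The inverse Mellin transform of a difference module is a holonomic $D$-module on the torus, with arbitrary support and singularities. In §3 we show that a twist by Gamma factors turns it into a smooth connection. A simple connection has a pluri-harmonic metric, whose Nahm transform we construct in §4 away from some walls of real codimension two. In §5 we identify this transform with the Mellin transform, bound its metric polynomially, and remove the walls. In §6 we prove full faithfulness and conclude.

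## 2. Preliminaries

We denote by $\Delta$ the sum of the second derivatives.

### 2.1. Removable singularities

**Lemma 2.1.** *Let $B\subset\mathbb C^m$ be a ball, and let $S$ be a finite union of real affine subspaces of codimension at least $2$. Let $b\not\equiv0$ be holomorphic on $B$, and assume that $S$ has measure zero in the hypersurface $\{b=0\}$. Let $H$ be a Hermitian metric on the trivial bundle over $B\setminus S$ with $\Lambda F(H)=0$ and $|H^{\pm1}|\le C|b|^{-2}$. Then $H$ extends to a smooth metric on $B$.*

*Proof.* The function $f=\log\operatorname{tr}H$ is subharmonic off $S$. Since $f+\log|b|^2$ is bounded above and $S$ is polar, $f+\log|b|^2$ extends subharmonically. Thus $\Delta f$ is a measure, and it is non-negative off $S$. It is also non-negative on $S$, because $\Delta\log|b|$ does not charge $S$. Hence $H$ is locally bounded, and likewise $H^{-1}$.

Now $\Delta\operatorname{tr}H\ge c|dH|^2$ locally. Integrating against logarithmic cut-off functions around $S$ shows that $dH\in L^2_{\rm loc}$ and that the equation holds weakly on $B$. A weak solution with $H^{\pm1}$ bounded and $dH\in L^2$ is $C^{1,\alpha}$ by [BS, Proposition 1], hence smooth. ∎

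### 2.2. Curvature decay

**Lemma 2.2.** *A monopole on $S^1\times\{|w|>R_0\}$ with $\phi=O(\log|w|)$ satisfies $F\to0$ at infinity.*

*Proof.* Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $\psi=-i\phi$, and put $m_k=\mu_1+\dots+\mu_k$. Since $\nabla^*\nabla\psi=0$, each $m_k$ is subharmonic. Its mean over $|w|=R$ is a convex function of $\log R$ of at most linear growth. So the measure $\nu=\sum\Delta m_k$ has finite mass near infinity. We claim that
$$\nu(B(p,\varrho))+\varrho^{-1}\sum_k\int_{B(p,\varrho)}|dm_k|\longrightarrow0\qquad(p\to\infty),\tag{2.1}$$
uniformly for $\varrho\le1/4$.

Cut off $m_k$ to a function $m$ on $S^1\times\mathbb C$ which equals $m_k$ near infinity. The Green function $G$ satisfies $|dG|\le C(\mathrm{dist}^{-2}+\mathrm{dist}^{-1})$. The components of $dm-dG*\Delta m$ are harmonic, and their means over large balls of $\mathbb R^3$ tend to zero, so they vanish. Therefore
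$$\varrho^{-1}\int_{B(p,\varrho)}|dm|\le C\int\frac{|\Delta m|}{1+\operatorname{dist}(p,\cdot)},$$
which proves (2.1).

By real analyticity, the multiplicities of the $\mu_a$ are locally constant off a closed null set. There, the diagonal blocks of $\nabla\psi$ are the scalars $d\mu_a$, and
$$\Delta m_k=2\sum_{a\le k<b}\frac{|(\nabla\psi)_{ab}|^2}{\mu_a-\mu_b}\qquad\text{if }\mu_k>\mu_{k+1}.$$
Consequently, on a region where $\nabla\psi$ and $[\psi,\nabla\psi]$ are bounded,
$$|\nabla\psi|^3\le C\Bigl(\nu+\sum|dm_k|\Bigr).\tag{2.2}$$

Suppose $|F|(p_j)\ge\delta>0$ with $p_j\to\infty$. Let $p_j'$ maximize $(1/4-\operatorname{dist}(p_j,\cdot))^2|F|$ on $B(p_j,1/4)$. Put $\varrho_j=c\,|F|(p'_j)^{-1/2}$ for a small fixed $c\le\sqrt\delta/8$. After rescaling $B(p_j',\varrho_j)$ to the unit ball, we have $|F|\le4c^2$ and $|F|(0)=c^2$.

Uhlenbeck's estimate for the associated instanton (see [M1, §2.4]) bounds $\nabla\nabla\psi$ and $[\psi,\nabla\psi]$ on the ball of radius $1/2$. The integral of $|\nabla\psi|^3$ over this ball is therefore bounded below. The left side of (2.1) is scale invariant, so this contradicts (2.2). ∎

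### 2.3. Wild harmonic bundles on the torus

Let $\mathbb T=(\mathbb C^*)^n$, with coordinates $z_j=e^{\rho_j+i\vartheta_j}$. Let $N$ be a simple algebraic flat connection on $\mathbb T$. It has a global algebraic frame by [Sw]. Let $(V,\mathbb D)$ be the underlying smooth flat bundle.

By [M4, Theorem 16.2.4 and §7.2], $V$ has a pluri-harmonic metric $h$, so that $\mathbb D=\bar\partial+\partial+\theta+\theta^\dagger$ with $(V,\bar\partial,\theta)$ a Higgs bundle. Moreover, there is a smooth projective compactification $Y$ of $\mathbb T$, with simple normal crossing boundary $D$, such that the following hold.

**(W1)** The Gram matrix of an algebraic frame of $N$ and its inverse are $O(e^{C|\rho|})$.

**(W2)** Each point of $D$ has a neighbourhood with a finite Galois cover, ramified along $D=\{\zeta_1\cdots\zeta_k=0\}$, on which the Higgs bundle decomposes as $\bigoplus V_{\mathfrak a,\alpha}$ with bounded projections. On $V_{\mathfrak a,\alpha}$,
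$$\theta-d\mathfrak a-\sum_{i\le k}\alpha_i\,d\log\zeta_i$$
is bounded with respect to $h$ and the Poincaré metric. The $\alpha_i$ are purely imaginary. Either $\mathfrak a=0$, or $\mathfrak a=\zeta^{-m}\cdot(\text{unit})$ with $0\ne m\in\mathbb Z_{\ge0}^k$.

We fix finitely many small charts of this kind which cover $D$.

## 3. Difference modules and connections on the torus

Let $\mathcal A=\bigoplus_v\mathbb C[s]\sigma^v$. The Mellin transform [LS] identifies $\mathcal A$ with the ring of differential operators on $\mathbb T$, by $\sigma^v=z^v$ and $s_j=-z_j\partial_{z_j}$. If $N$ is holonomic, then $K\otimes_{\mathbb C[s]}N$ is a difference module. A simple $\mathcal A$-module is either torsion or torsion-free over $\mathbb C[s]$.

We shall often use that $\mathbb Z^n$-orbits are Zariski dense. Thus an invariant subset of $\mathbb C^n$ contained in an algebraic hypersurface is empty.

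### 3.1. Lattices

The next lemma is a form of Sabbah's theorem on the poles of difference systems [Sa].

**Lemma 3.1.** *Let $M$ be a difference module. There are an arrangement $\mathcal H$ and a finitely generated $\mathbb C[s]$-submodule $L$ spanning $M$, with the following properties.*

1. *For each $v$ we have $b_vL\subset\sigma^vL$, where $b_v$ is a product of equations $\ell(s)-c$ of hyperplanes of $\mathcal H$ with $\ell(v)\ne0$.*
2. *Off $\mathcal H$, $L$ is locally free and $\sigma$-invariant.*
3. *A simple $\mathcal A$-submodule $N$ spanning $M$ has the same localization as $L$ at every point off $\mathcal H$.*

*Proof.* Let $L^0$ be the $\mathbb C[s]$-span of a basis. Let $\mathcal S$ be the finite set of prime divisors at which $L^0$ differs from some $\sigma_j^{\pm1}L^0$. For a prime divisor $Q$ with stabilizer $\Gamma\subset\mathbb Z^n$, consider the lattices
$$\Lambda(v)=(\sigma^vL^0)_Q=\sigma^v(L^0_{Q+v}).$$
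Neighbouring points of $\mathbb Z^n$ give the same lattice, outside finitely many cosets of $\Gamma$. We define $L_Q$ as follows.

- If the orbit of $Q$ misses $\mathcal S$, put $L_Q=L^0_Q$.
- If $\operatorname{rank}\Gamma\le n-2$, the complement of a large neighbourhood of $\Gamma\otimes\mathbb R$ is connected. So $\Lambda(v)$ is constant outside finitely many cosets. Let $L_Q$ be this value.
- Otherwise $Q$ is a hyperplane $\ell(s)=c$, and $\Lambda(v)$ takes constant values $\Lambda^\pm$ for $\pm\ell(v)\gg0$. Put $L_Q=\Lambda^+$ if $\operatorname{Re}c>0$, and $L_Q=\Lambda^-$ if not.

Let $\mathcal H$ consist of the divisors of the last kind. We have $L_Q=L_Q^0$ for all but finitely many $Q$, so $L=\bigcap_QL_Q$ is finitely generated and reflexive. Moreover $(\sigma^vL)_Q=L_Q$, except when $Q\subset\mathcal H$ and exactly one of $\operatorname{Re}c$ and $\operatorname{Re}c+\ell(v)$ is positive. This gives (1) and the invariance in (2). The non-free locus off $\mathcal H$ is invariant, hence empty.

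For (3), simplicity gives $N=\sum_v\sigma^v(N\cap L)$. So $N\subset L$ after localizing at a point off $\mathcal H$. The set of such points where the inclusion is strict is invariant. It lies in the support of $L/(N\cap L)$, so it is empty. ∎

### 3.2. Twist by Gamma factors

For $k\in\mathbb Z^n$, let $G_k=K\gamma$ be the difference module of $\prod_j\Gamma(s_j)^{k_j}$. Thus $\sigma_j\gamma=s_j^{k_j}\gamma$.

**Proposition 3.2.** *Let $M$ be a simple difference module. There are $k\in\mathbb Z^n$ and a simple algebraic flat connection $N$ on $\mathbb T$ such that $K\otimes N\simeq M\otimes G_k$.*

*Proof.* Take $L$ and $\mathcal H$ from Lemma 3.1, and generators $m_a$ of $L$. Let $\mathcal L$ consist of the linear forms occurring in $\mathcal H$, together with $s_1,\dots,s_n$. Call a primitive vector an *edge* if it spans an intersection of kernels of forms in $\mathcal L$. For each of the finitely many edges $v$, write
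$$b_vm_a=\sum_{a'}c_{v,a,a'}\,\sigma^vm_{a'},\qquad c_{v,a,a'}\in\mathbb C[s].$$
Let $d\ge0$ bound the degrees of these coefficients. Choose $k$ with $|k\cdot v|>d$ for every edge, and choose the sign of each edge so that $k\cdot v>d$.

We have $\sigma^v\gamma=(g_v^+/g_v^-)\gamma$. Here $g_v^\pm$ are products of integer translates of the $s_j$ with $v_j\ne0$, and $\deg g_v^+-\deg g_v^-=k\cdot v$. The elements $\tilde m_a=m_a\otimes\gamma$ satisfy
$$g_v^+b_v\,\tilde m_a=\sum_{a'}g_v^-c_{v,a,a'}\,\sigma^v\tilde m_{a'},$$
and the right side has lower degree in $s$ than the left side.

Filter $\tilde N=\sum\mathcal A\tilde m_a$ by the degree in $s$. The finitely generated $\mathbb C[z^{\pm1}][s]$-module $\operatorname{gr}\tilde N$ is killed by the leading form $p_v$ of $g_v^+b_v$. This form is a product of forms $\ell\in\mathcal L$ with $\ell(v)\ne0$.

The $p_v$ have no common zero $\xi\ne0$. Indeed, the intersection of those kernels which contain $\xi$ contains an edge $v$. Then $\ell(\xi)=0$ implies $\ell(v)=0$, so $p_v(\xi)\ne0$.

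It follows that $\operatorname{gr}\tilde N$, and hence $\tilde N$, is finite over $\mathbb C[z^{\pm1}]$. So $\tilde N$ is a flat connection. Any simple subconnection $N$ spans the simple module $M\otimes G_k$. ∎

## 4. The Nahm transform

### 4.1. Statement

We shall prove the following theorem in §§4–5.

**Theorem 4.1.** *Let $N$ be a simple algebraic flat connection on $\mathbb T$ with $K\otimes N\ne0$. There is a tempered pure imaginary monopole $E$ with $\mathbf M(E)\simeq K\otimes N$.*

The assumption $K\otimes N\neq0$ is not used before §5.3.

### 4.2. A family of operators

We use the notation of §2.3. For $q=(r,t,w)\in\mathbb R^n\times X^{\rm cov}$, put
$$\theta_w=\theta+\tfrac12\,w\cdot d\log z,$$
$$\mathbb D_q=\mathbb D+(x+ir)\cdot d\rho+is\cdot d\vartheta,\qquad 
\mathbb D''_q=\bar\partial+\theta_w+\tfrac i2(r+it)\cdot d\log\bar z .$$
These are the flat connection and the Higgs differential of $V$ twisted by a harmonic bundle of rank one. The family $\mathbb D_q$ is $J$-holomorphic, and the family $\mathbb D_q''$ is $I$-holomorphic.

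Let $\omega$ be the sum of the flat invariant Kähler metric of $\mathbb T$ and a Poincaré-type Kähler metric of $Y\setminus D$. It is complete, and the following have bounded norm:

- the forms $d\log z_j$;
- the vector fields $\xi_i=\zeta_i\partial_{\zeta_i}$ for $i\le k$;
- the forms $d\log|\zeta_i|/\log|\zeta_i|$ for $i\le k$;
- the differentials of smooth functions on $Y$.

In particular, the two families depend on $q$ through bounded operators on $L^2$. By the Kähler identities [Si], the Laplacian of $\mathbb D_q$ is twice that of $\mathbb D_q''$. Let $E_q$ be their common $L^2$-kernel.

In a chart, put $\ell_i(w)=\sum_j\operatorname{ord}_{\zeta_i}(z_j)\,w_j$. This form is non-zero, since some $z_j$ has a zero or a pole along each boundary divisor. The *walls* are the finitely many sets $\ell_i(w)+2\alpha_i=0$. Because $\alpha_i$ is imaginary, each wall has the form
$$\ell(x)=0,\qquad \ell(y)=c\quad(c\in\mathbb R).\tag{4.1}$$
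Let $X^\circ\subset X$ be their complement. It is connected.

### 4.3. Estimate at infinity

All commutators below are graded.

**Lemma 4.2.** *For each $\epsilon>0$ there is $C$ with the following property. Suppose that $w$ is at distance at least $\epsilon$ from the walls. Then, on*
$$U_w=\{|\rho|>C\log(2+|w|)\},$$
*there is a smooth bundle endomorphism $\kappa$ of the $V$-valued forms, of degree $-1$, with $|\kappa|\le C$ and $[\mathbb D''_q,\kappa]=1$. The Koszul complex of $\theta_w$ is exact on $U_w$.*

*Proof.* Put $W=A(2+|w|)$, where $A$ is large depending on $\epsilon$. For $C$ large, $U_w$ is covered by the regions $\min_{i\le k}|\zeta_i|<W^{-5}$ of our charts. On $V_{\mathfrak a,\alpha}$, (W2) gives
$$\theta_w(\xi_i)=\xi_i\mathfrak a+\alpha_i+\tfrac12\ell_i(w)+O(|w||\zeta_i|)+O\bigl(|\log|\zeta_i||^{-1}\bigr).$$
This endomorphism has a uniformly bounded inverse in two cases.

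- Suppose $\mathfrak a\ne0$, $|\zeta^m|\le W^{-2}$ and $m_i>0$. Then $|\xi_i\mathfrak a|\ge cW^2$, and the other terms are $O(W)$.
- Suppose $|\zeta_i|\le W^{-4}$, and either $\mathfrak a=0$ or $|\zeta^m|\ge W^{-3}$. In the latter case $m_i=0$, so $\xi_i\mathfrak a=O(|\zeta_i\zeta^{-m}|)=O(W^{-1})$. Hence $\theta_w(\xi_i)=\alpha_i+\ell_i(w)/2+O(1/\log W)$.

These cases cover the region. Form a subordinate partition of unity $(\chi_a)$ from fixed cut-off functions of $\log|\zeta^m|/\log W$ and $\log|\zeta_i|/\log W$. Where the derivative of such a cut-off is non-zero, every $\log|\zeta_i|$ occurring in its argument is $O(\log W)$. So the $d\chi_a$ are bounded independently of $w$.

On each summand take $\sum_a\chi_a\,\iota_{\xi_{i(a)}}\theta_w(\xi_{i(a)})^{-1}$. Add over the summands, average over the Galois group, and patch by a fixed partition of unity on $Y$. We obtain a bounded $\kappa_0$ of bidegree $(-1,0)$ with $[\theta_w,\kappa_0]=1$. This proves the last assertion.

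Apart from the cut-off functions, all factors of $\kappa_0$ are holomorphic. Thus $[\mathbb D_q'',\kappa_0]=1+\eta$, where $\eta=[\bar\partial,\kappa_0]$ is a bounded endomorphism of bidegree $(-1,1)$. It is nilpotent, and it commutes with $\mathbb D_q''$ because $(\mathbb D''_q)^2=0$. Put $\kappa=\kappa_0(1+\eta)^{-1}$. ∎

Let $\Sigma\subset\mathbb T\times\mathbb C^n$ be the set of $(z,w)$ such that $0$ is a joint eigenvalue of $\theta_w$ at $z$. It is algebraic, since the characteristic polynomials of $\theta$ are meromorphic on $Y$. We denote its fibres by $\Sigma_w\subset\mathbb T$.

**Lemma 4.3.** *Let $w$ be at distance at least $\epsilon$ from the walls.*

1. *The operators $\mathbb D_q+\mathbb D_q^*$ and $\mathbb D_q''+(\mathbb D_q'')^*$ are Fredholm.*
2. *Each $\psi\in E_q$ satisfies $\|\,|\rho|\psi\|\le C_\epsilon\log(2+|w|)\,\|\psi\|$.*
3. *$\Sigma_w$ is finite, and $E_q$ consists of $n$-forms. At $r=0$, the map $\psi\mapsto[e^{-t\cdot\rho}\psi]$ identifies $E_q$ with $\mathbb H^n(\mathbb T^{\rm an},(V\otimes\Omega^\bullet,\theta_w))$.*

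*Proof.* For $f$ supported in $U_w$, pair $f=\mathbb D_q''\kappa f+\kappa\mathbb D_q''f$ with $f$. We obtain
$$\|f\|\le C\bigl(\|\mathbb D_q''f\|+\|(\mathbb D_q'')^*f\|\bigr).\tag{4.2}$$
Interior ellipticity and Rellich's lemma now give (1).

For (2), put $R=C\log(2+|w|)+1$ and $g=\min\{(|\rho|-R)_+,m\}$. Apply (4.2) to $(e^{\delta g}-1)\psi$. For $\delta$ small depending only on $\epsilon$, it gives $\|e^{\delta g}\psi\|\le2\|\psi\|$. Let $m\to\infty$.

For (3), let $\chi$ be supported in $U_w$ and equal to $1$ near infinity. The chain map $1-[\mathbb D''_q,\chi\kappa]$ takes values in compactly supported forms. It is homotopic to the identity on both the $L^2$-complex and the $L^2_{\rm loc}$-complex, so these have the same cohomology. After multiplication by $e^{-t\cdot\rho}$, the latter complex computes the hypercohomology of the Koszul complex.

The cohomology sheaves of the Koszul complex have support $\Sigma_w$. This analytic set is compact by Lemma 4.2, hence finite. By the acyclicity lemma, a complex of vector bundles in degrees $0,\dots,n$ on an $n$-fold, with cohomology of finite support, is exact in degrees below $n$. ∎

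### 4.4. The monopole away from the walls

The index is locally constant. So, by Lemma 4.3, the $E_q$ form a smooth subbundle of the trivial bundle of $L^2$-forms. Let $\Pi_q$ be the orthogonal projection onto $E_q$, and put $\widetilde\nabla=\Pi\circ d$.

Multiplication by $e^{-ir\cdot\rho-iv\cdot\vartheta}$ covers translation by $(r,v)\in\mathbb R^n\times\mathbb Z^n$. The bundle therefore descends to $X^\circ$, with Higgs fields
$$\phi_j=-i\,\Pi\rho_j\Pi .\tag{4.3}$$

**Proposition 4.4.** *$E$ is a monopole on $X^\circ$. The eigenvalues of its holonomy in the direction $v\in\mathbb Z^n$ are the numbers $z^v$ with $z\in\Sigma_w$.*

*Proof.* Let $d_q$ be either family of operators, with the corresponding complex structure. Put $A(\xi)\psi=(1-\Pi)\partial_\xi\psi$. For $\xi$ of type $(0,1)$, differentiating $d_q\psi=0$ and $d_q^*\psi=0$ gives
$$A(\xi)\psi\in\operatorname{Im}d_q,\qquad A(\bar\xi)\psi\in\operatorname{Im}d_q^* .\tag{4.4}$$
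These spaces are orthogonal. By the Gauss formula
$$\langle F(\xi,\xi')\psi,\psi'\rangle=\langle A(\xi')\psi,A(\bar\xi)\psi'\rangle-\langle A(\xi)\psi,A(\bar\xi')\psi'\rangle,$$
we get $F^{0,2}=0$ for both $I$ and $J$. Since $\widetilde\nabla$ is unitary, $E$ is a monopole.

By (4.4), the isomorphism of Lemma 4.3(3) carries $\nabla_{t_j}-i\phi_j$ to $\partial_{t_j}$. So the holonomy is multiplication by $e^{v\cdot\rho}e^{iv\cdot\vartheta}=z^v$ on a module of finite length with support $\Sigma_w$. ∎

## 5. Comparison with the Mellin transform

Put $\mathbb D^s=\mathbb D+s\cdot d\log z$. The top algebraic de Rham cohomology of $(N,\mathbb D^s)$ is the fibre $N_s$ of the $\mathbb C[s]$-module $N$. We have
$$\mathbb D_q=\mu_q^{-1}\circ\mathbb D^s\circ\mu_q,\qquad \mu_q=e^{(x+ir-s)\cdot\rho},\qquad|\mu_q|=e^{-\tau\cdot\rho}.\tag{5.1}$$
The modulus of $\mu_q$ depends only on $\tau$. This will be the source of the polynomial bounds.

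### 5.1. Forms of moderate growth

Put $\langle\rho\rangle=(1+|\rho|^2)^{1/2}$ and $L^2_{\rm mod}=\bigcup_ke^{k\langle\rho\rangle}L^2$. By (W1), this union does not change if we measure forms by an algebraic frame and the flat metric.

**Lemma 5.1.**

1. *The inclusion of the algebraic de Rham complex of $(N,\mathbb D^s)$ in $\{f\in L^2_{\rm mod}\mid\mathbb D^sf\in L^2_{\rm mod}\}$ is a quasi-isomorphism.*
2. *For each $k$ there are a finite dimensional subspace $N^{(k)}\subset N$ and bounded operators $R_s$ from the $n$-forms in $e^{k\langle\rho\rangle}L^2$ to $N^{(k)}$, polynomial in $s$, such that $R_sf$ represents the class in $N_s$ of each closed $f$.*

*Proof.* We use an algebraic frame and the flat metric. The Levi form of $\langle\rho\rangle$ is at least $c\langle\rho\rangle^{-3}$. Let $k\ge0$, and let $g\in e^{k\langle\rho\rangle}L^2$ be a $\mathbb D^{0,1}$-closed form of positive antiholomorphic degree. Hörmander's theorem [H] gives a solution $Sg\in e^{(k+1)\langle\rho\rangle}L^2$ of $\mathbb D^{0,1}Sg=g$.

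We take the minimal solution. It is killed by the weighted adjoint, so interior estimates bound its first derivatives in the same space. Thus $\mathbb D^sS$ is bounded between fixed weighted spaces, and it is affine in $s$.

Suppose that $f\in L^2_{\rm mod}$ and that $\mathbb D^sf$ is algebraic. If the highest antiholomorphic degree in $f$ is positive, the component $g$ of that degree is $\mathbb D^{0,1}$-closed. Replacing $f$ by $f-\mathbb D^sSg$ lowers this degree. After at most $n$ steps we reach a holomorphic form of moderate growth, which is algebraic. This proves both surjectivity and injectivity in (1).

For (2), compose these $n$ steps. To define the composite on all forms, precede each $S$ by the orthogonal projection onto $\ker\mathbb D^{0,1}$, and end with the projection onto holomorphic forms. The holomorphic forms in a fixed weighted space form a finite dimensional space. ∎

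### 5.2. Change of weights

Call $s$ *regular* if $\ell(\operatorname{Im}s)\ne c$ for every wall (4.1). Then $\mathbb R^n_x\times\{s\}$ meets no wall.

**Lemma 5.2.** *If $s$ is regular, then $\psi\mapsto[\mu_q\psi]$ is an isomorphism $E_q\to N_s$.*

*Proof.* By Lemma 5.1 and (5.1), it suffices to show that the inclusions between the $\mathbb D_q$-complexes on the spaces $e^{k\langle\rho\rangle}L^2$ are quasi-isomorphisms. The $k$-th complex is isomorphic to the $L^2$-complex of $d_k=\mathbb D_q+k\,d\langle\rho\rangle$.

First, $A_k=d_k+d_k^*$ is Fredholm. Far out in a narrow cone around a unit vector $e\in\mathbb R^n_\rho$, the operator $d_k$ is close in norm to $\mathbb D_{q'}$, where $q'$ is obtained by replacing $x$ by $x+ke$. These $q'$ lie in a compact set disjoint from the walls, so (4.2) holds for them uniformly. It then holds for $d_k$ on each such cone. A partition of unity in $\rho/|\rho|$ has gradients $O(|\rho|^{-1})$. Hence (4.2) holds for $d_k$ outside a compact set.

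Now fix $k$. Conjugation by $e^{\delta\langle\rho\rangle}$ changes $A_k$ by an operator of norm $O(\delta)$. So, for small $|\delta|$, the resolvent of $A_k$ on a small circle around $0$ is bounded on $e^{\delta\langle\rho\rangle}L^2$; this is the Combes–Thomas argument. By contour integration, the harmonic projection $\Pi$ and the homotopy $Q=d_k^*A_k^{-2}(1-\Pi)$ are bounded there too.

The identities $1-\Pi=[d_k,Q]$ and $\Pi d_k=d_k\Pi=0$ persist by density. They identify the cohomology for all nearby weights with $\operatorname{Im}\Pi$, compatibly with the inclusions. ∎

### 5.3. Norm estimate

Put $M=K\otimes N$, and fix a basis $\mathbf e$ of $M$. By Lemma 3.1, the fibres $N_s$ form a vector bundle $\mathcal N$ off an arrangement $\mathcal H$. Off $\mathcal H$ and the walls, define
$$\Phi:E\to\mathcal N,\qquad\Phi(\psi)=[\mu_q\psi]=[R_s(\mu_q\psi)].$$
For $\tau$ in a compact set, a single weight $k$ suffices in Lemma 5.1.

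The operator $R_s\mu_q$ is $J$-holomorphic in $q$, so $\Phi$ is mini-holomorphic by (4.4). Translation by $v$ multiplies $\mu_q^{-1}$ by $e^{v\cdot\rho}$, and the identification of the fibres multiplies by $e^{iv\cdot\vartheta}$. Hence pull-back by this translation corresponds under $\Phi$ to $z^v=\sigma^v$.

**Proposition 5.3.** *After enlarging $\mathcal H$, the map $\Phi$ is an isomorphism off $\mathcal H$ and the walls. For $\tau$ in a compact set, its matrix with respect to a unitary frame and $\mathbf e$ satisfies*
$$|\Phi^{\pm1}|\le C(1+|s|)^C\,|b(s)|^{-1}\tag{5.2}$$
*for some polynomial $b\ne0$, uniformly up to the walls.*

*Proof.* The bound for $\Phi$ follows from Lemma 5.1(2) and (5.1), by taking a common denominator for the coordinates of $N^{(k)}$.

Let $N'$ be the pull-back of $N^\vee$ by $z\mapsto z^{-1}$, with the induced harmonic and Kähler metrics. It has the same walls. The pairing $\int\psi\wedge\psi'$ of harmonic $n$-forms identifies its Nahm transform isometrically with $E^\vee$.

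By Lemma 5.2, $\operatorname{rank}E=\dim M>0$, and so $N_s'\neq0$ for all regular $s$. A countably generated torsion module has zero fibres at very general points. Thus $N'$ is torsion-free. After enlarging $\mathcal H$, we obtain $\Phi':E^\vee\to\mathcal N'$, with the same upper bound.

Consider the mini-holomorphic section $B=(\Phi\otimes\Phi')(\mathrm{id}_E)$ of $\mathcal N\otimes\mathcal N'$. It is independent of $x$ for regular $s$, and hence for all $s\notin\mathcal H$ by continuity. Given $s$, choose $x$ off the walls with $|\tau|\le1$. The upper bounds show that a polynomial multiple of $B$ has polynomial growth. So $B$ is rational.

By Lemma 5.2, $B$ is generically non-degenerate. Its degeneracy locus off $\mathcal H$ is invariant, hence empty. Finally, $\Phi^{-1}={}^t\Phi'\,B^{-1}$, which gives the remaining bound. ∎

### 5.4. Extension across the walls

**Proposition 5.4.** *$E$ extends to a monopole on $X\setminus Z(\mathcal H)$. It is tempered, and $\mathbf M(E)\simeq M$.*

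*Proof.* Let $P\notin Z(\mathcal H)$. Take a box $B_x\times B_s$ around a lift of $P$, so small that every wall and every hyperplane of $\mathcal H$ meeting it passes through $P$. Choose $x_0\in B_x$ with $\ell(x_0)\ne0$ for all walls, and a holomorphic frame $\mathbf f$ of $E$ on $\{x_0\}\times B_s$. Using $\Phi$, extend $\mathbf f$ independently of $x$ to the complement of $\mathcal H$ and the walls.

We claim that $\mathbf f$ is a frame on the whole complement of the walls. Let $\ell'(s)=c'$ be a hyperplane of $\mathcal H$ through $P$. Since $P\notin Z(\mathcal H)$, we have $\ell'(x(P))\ne0$. The forms $\ell$ of the walls through $P$ vanish at $x(P)$, so none is proportional to $\ell'$.

Therefore, for $s$ in a dense open subset of this hyperplane, $B_x\times\{s\}$ meets no wall. Near such $s$, $\mathbf f$ is obtained from $x_0$ by parallel transport, and so is a frame. Hartogs' theorem, applied to the matrix of $\mathbf f$ in a local mini-holomorphic frame and to its inverse, proves the claim.

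By (5.2), the Gram matrix of $\mathbf f$ and its inverse are bounded by a power of $|b(s)|^{-1}$. Each wall lies in some $\{\ell(x)=0\}$, so it has measure zero in $\{b(s)=0\}$. Lemma 2.1, in the coordinates $(x+ir,s)$, extends the Gram matrix smoothly. Transition matrices between such frames are bounded and holomorphic, so these extensions glue. The monopole equations hold by continuity.

By (5.2), $\Phi^{-1}(\mathbf e)$ and its dual frame are moderate. This proves the last assertion. ∎

### 5.5. Restriction to lines

It remains to show that $E$ is pure imaginary. Consider a generic line with $w=w_0+uv$ and $w_0\in i\mathbb R^n$. It meets $Z(\mathcal H)$ in finitely many points.

*Dirac singularities.* Near such a point, use centred mini-complex coordinates $(x',s')$. The Gram matrix of $\Phi^{-1}(\mathbf e)$ and its inverse are bounded by a power of $|s'|^{-1}$. Hence the scattering map across the point is meromorphic.

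The pull-back of the mini-holomorphic bundle by the Hopf map therefore extends holomorphically over $0\in\mathbb C^2$ [M1, §2.2]. In this extension $\Phi^{-1}(\mathbf e)$ is a meromorphic frame. The pulled-back metric is Hermitian–Einstein, and it is smooth at $0$ by Lemma 2.1. This says that the singularity is of Dirac type.

*Decay.* For large $|u|$, the line stays at a positive distance from the walls. By (4.3) and Lemma 4.3(2), $\phi=O(\log|u|)$. Lemma 2.2 gives $F\to0$.

*Residues.* By Proposition 4.4, each eigenvalue of the holonomy is $g=z(u)^v$, where $(z(u),w_0+uv)$ is a Puiseux branch in $\Sigma$. Along this branch, the meromorphic form $-\frac12w\cdot d\log z$ is an eigenvalue of $\theta$.

If $z(u)$ converges in $\mathbb T$, this form has no pole. If $z(u)$ converges to a point of $D$, then by (W2) its residue is a rational combination of the $\alpha_i$. In both cases
$$u\,d\log g=w\cdot d\log z-w_0\cdot d\log z$$
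has imaginary residue. Theorem 4.1 is proved. ∎

## 6. Proof of the main theorem

### 6.1. Invariant sections in one variable

For $n=1$, $J$ is the complex structure with twistor parameter $\lambda=-i$ in [M1]. The coordinates $(t_1,\beta_1)$ used there are $(\tau,2s)$.

Let $E$ be of GCK type on $S^1\times\mathbb C_u$. On a suitable ramified cover $u=u_q^q$ near infinity, its holonomy is $\bigoplus\gamma u_q^{-m}\exp(2if_{m,\gamma})$, where the eigenvalues of $f_{m,\gamma}$ tend to zero [M1, §6.2]. Each summand has an associated formal filtered $\lambda$-connection $\widehat V_{m,\gamma}$. We need two facts.

- **(F1)** [M1, §§3.1, 3.5, 7.3]. A mini-holomorphic section of $E$ of polynomial growth near infinity induces a flat section of $\widehat V_{0,1}$. If that section has parabolic degree $a'$, then the original section is $O(|u_q|^{a'+\epsilon})$ on each slice $\tau=\mathrm{const}$, for every $\epsilon>0$.
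- **(F2)** [M1, §10.1]. On the regular part of $\widehat V_{0,1}$, each pair consisting of a parabolic weight and an eigenvalue of the residue has the form
$$\bigl(a+2\operatorname{Re}(\lambda\bar\beta),\ \beta-a\lambda-\bar\beta\lambda^2\bigr).$$
Here $a\in\mathbb R$, and $\beta$ is the residue of an eigenvalue of $f_{0,1}\,du$.

**Lemma 6.1.** *Let $E$ be of GCK type and satisfy (1.1). Let $f$ be a mini-holomorphic section on the complement of the singular points, of polynomial growth at infinity. Then $|f|$ is constant.*

*Proof.* Assume $f\ne0$. On the summand $(0,1)$ we have
$$\operatorname{Res}u\,d\log g=-\operatorname{Res}\log g\,du=-2i\beta .$$
So $\beta$ is real by (1.1). For $\lambda=-i$, the pairs in (F2) become $(a,\,2\beta+ia)$.

A formal flat section lies in the regular part, and its leading term is killed by the residue. This forces $a=0$. By (F1), $|f|=O(|u|^\epsilon)$ on each slice. The estimate is uniform in $\tau$, since $\phi=O(\log|u|)$ implies that moving $\tau$ by $\delta$ changes $|f|$ by a factor at most $|u|^{C\delta}$.

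Near a Dirac singularity $f$ is bounded, by Hartogs' theorem on the Hopf lift. Hence $\log|f|$ is subharmonic on $S^1\times\mathbb C$ and is at most $o(\log|u|)$.

For any $A$, the mean of $\max(\log|f|,-A)$ over $|u|=R$ is convex and non-decreasing in $\log R$. It is $o(\log R)$, so it is constant. This function is therefore harmonic and bounded below, and hence constant. ∎

### 6.2. Full faithfulness

**Proposition 6.2.** *Let $E$ be a tempered pure imaginary monopole. Every $\sigma$-invariant $f\in\mathbf M(E)$ is $\widetilde\nabla$-parallel.*

*Proof.* The polar set of $f$ off $\mathcal H$ is invariant, hence empty. So $f$ is a mini-holomorphic section on the part of $X$ where $s\notin\mathcal H$.

Restrict $f$ to a generic line through $\{x=0\}$, with coordinates $x'=\operatorname{Re}u$ and $s'=t'+i\operatorname{Im}u$. It is defined off finitely many real lines $s'=\mathrm{const}$. Every point has a lift with $t'-x'\in[0,1]$, and then $|s'-u|\le1$. Moderation therefore gives $|f|\le C|u|^C$ for large $|u|$.

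By Riemann's theorem, $f$ extends across both ends of each exceptional real line. All singular points lie in $\{x'=0\}$. So parallel transport in $x'$ extends $f$ to the complement of the singular points. By Lemma 6.1, $|f|$ is constant on the line.

By continuity, we obtain
$$|f|(x'v,\,s+s'v)=|f|(0,s)$$
for every primitive $v$, wherever both sides are defined. Taking coordinate vectors for $v$ shows that $|f|(0,\cdot)$ is constant. Since rational directions are dense in $\mathbb R^n_x$, $|f|$ is constant everywhere.

The Bochner formula $\Delta|f|^2=2|\widetilde\nabla f|^2$ shows that $f$ is parallel. It then extends to $X\setminus Z(\mathcal H)$. ∎

Applying this to $E_1^\vee\otimes E_2$ shows that $\mathbf M$ is full. It is faithful because moderate sections span the generic fibres.

### 6.3. Construction of monopoles

For $n=1$, the connection $d-dz$ on $\mathbb C^*$ has Mellin transform $G_1$. Let $E_\Gamma$ be its monopole. Its Higgs field on $\mathbb C^*$ is $\theta=-dz/2$, so the holonomy of $E_\Gamma$ is $g=w$.

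The pull-back $E_{\Gamma,j}$ by the $j$-th projection of $X$ is tempered. On a generic line it is trivial if $v_j=0$. Otherwise it is the pull-back of $E_\Gamma$ by a covering homothety, so it is of GCK type, with holonomy $(w_{0,j}+v_ju)^{v_j}$. Condition (1.1) holds because $w_{0,j}$ is imaginary. Thus $E_{\Gamma,j}$ is pure imaginary.

Let $M$ be simple. Take $k$ and $N$ from Proposition 3.2, and let $E_N$ be the monopole of Theorem 4.1. Then
$$E=E_N\otimes\bigotimes_jE_{\Gamma,j}^{\otimes(-k_j)}\tag{6.1}$$
satisfies $\mathbf M(E)\simeq M$. Direct sums give all semisimple modules.

### 6.4. Semisimplicity

Let $E\neq0$ be any tempered pure imaginary monopole, and let $M_1\subset\mathbf M(E)$ be a simple submodule. By §6.3, $M_1\simeq\mathbf M(E_1)$. By §6.2, the inclusion comes from a parallel injection $E_1\to E$.

The orthogonal complement of its image is again a tempered pure imaginary monopole. By induction on the rank, $\mathbf M(E)$ is semisimple. This completes the proof of Theorem 1.3. ∎

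### 6.5. Proof of Corollary 1.4

In any tensor construction on $E$, sub-monopoles and morphisms correspond to subspaces and maps invariant under the compact group in (1). So (1) follows from Theorem 1.3 and Tannaka duality.

For (2), we may assume that $E$ is given by (6.1). The variety $\Sigma$ has pure dimension $n$, being the spectral cover of $\theta$. The eigenvalues of $\theta$ are closed forms because $\partial\theta=0$. Hence $w\cdot d\log z$ is closed on $\Sigma$, and $\Sigma$ is Lagrangian.

By Proposition 4.4, the joint eigenvalues for $E$ are $g_j=z_jw_j^{-k_j}$ with $z\in\Sigma_w$. This birational substitution preserves the symplectic form. ∎

## References

- [B] J. Bonsdorff, *Autodual connection in the Fourier transform of a Higgs bundle*, Asian J. Math. 14 (2010).
- [BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and analysis on complex manifolds, World Scientific, 1994.
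- [C] K. Corlette, *Flat G-bundles with canonical metrics*, J. Differential Geom. 28 (1988).
- [CGV] S. Cecotti, D. Gaiotto, C. Vafa, *$tt^*$ geometry in 3 and 4 dimensions*, JHEP 05 (2014), 055.
- [CK] S. Cherkis, A. Kapustin, *Nahm transform for periodic monopoles and N=2 super Yang–Mills theory*, Comm. Math. Phys. 218 (2001).
- [FJ] P. Frejlich, M. Jardim, *Nahm transform for Higgs bundles*, arXiv:math/0702832.
- [FZ] A. Ferrari, D. Zhang, *Berry connections for 2d (2,2) theories, monopole spectral data & (generalised) cohomology theories*, arXiv:2311.08454.
- [H] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965).
- [KS] M. Kontsevich, Y. Soibelman, *Riemann–Hilbert correspondence in dimension one, Fukaya categories and periodic monopoles*, preprint.
- [LS] F. Loeser, C. Sabbah, *Équations aux différences finies et déterminants d'intégrales de fonctions multiformes*, Comment. Math. Helv. 66 (1991).
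- [M1] T. Mochizuki, *Periodic monopoles and difference modules*, Lecture Notes in Math. 2300, Springer, 2022; arXiv:1712.08981.
- [M2] T. Mochizuki, *Doubly periodic monopoles and q-difference modules*, arXiv:1902.03551.
- [M3] T. Mochizuki, *Triply periodic monopoles and difference modules on elliptic curves*, arXiv:1903.03264.
- [M4] T. Mochizuki, *Wild harmonic bundles and wild pure twistor D-modules*, Astérisque 340 (2011).
- [Sa] C. Sabbah, *Lieu des pôles d'un système holonome d'équations aux différences finies*, Bull. Soc. Math. France 120 (1992).
- [Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).
- [Sw] R. Swan, *Projective modules over Laurent polynomial rings*, Trans. Amer. Math. Soc. 237 (1978).
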